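\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pp}{P_{+}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Corners and Singularities in the Stokes Problem]{Corners and Singularities in the Planar Stokes Problem with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a two dimensional viscous fluid whose free boundary moves under surface tension alone. For every angle in $(0,2\pi)$ we construct a self-similar solution which is a wedge of this angle at $t=0$ and is analytic for $t>0$. We also determine the singularities that can form from a smooth simply connected drop of arbitrary shape. The drop never pinches off and never creates a corner. Either it converges exponentially to a disc, or in finite time its boundary touches itself from the outside or forms an inward cusp. All three cases occur.
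\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When inertia is negligible, a viscous incompressible fluid obeys the Stokes equations. For a fluid of unit viscosity filling a region $\Omega(t)\subset\R^2$, they read
\begin{align}\label{eq:Stokes}
-\Delta u+\nabla p=0,\qquad \nabla\cdot u=0\qquad\text{in }\Omega(t),
\end{align}
where $u$ is the velocity and $p$ is the pressure. We assume that there is no outer fluid and no gravity, and that the coefficient of surface tension is one. The boundary conditions are then
\begin{align}\label{eq:bc}
(\nabla u+\nabla u^{T})n-pn=-\kappa n,\qquad V=u\cdot n\qquad\text{on }\partial\Omega(t).
\end{align}
Here $n$ is the outward unit normal, $\kappa$ is the curvature (positive for a disc) and $V$ is the normal velocity of the boundary. This is the standard model of viscous sintering. It is locally well-posed, and drops close to a disc exist for all time and converge to a disc. See \cite{Pr95, GuPr97, FrRe02, EsPr06} and the references therein. Away from the disc, most of what is known comes from special families of exact solutions \cite{Ho90, Ri92, Ri97, CrTa98}.

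This paper is about two questions for large data. The first is how a corner evolves. Miksis and Vanden-Broeck \cite{MiVa99} computed self-similar flows of a viscous wedge surrounded by a second fluid. For a single fluid, Billingham \cite{Bi05} derived the similarity problem that governs the tip of the wedge and studied it numerically and asymptotically. The second question goes in the other direction: how can a smooth drop lose its regularity? The local theory does not exclude that a neck of fluid breaks, that a corner forms, or that the boundary becomes rough. To the best of our knowledge, neither question has a rigorous answer.

For other interface problems there has been recent progress on the first question. Self-similar solutions starting from a nearly flat corner were constructed for the Muskat problem in \cite{GaGoNgPa22}, and for the Hele-Shaw problem with surface tension by Agrawal and Patel \cite{AgPa25}. See \cite{WaYa26} for cones in three dimensions and \cite{CaCaGaGoPa26} for capillary water waves.

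Here we answer both questions for \eqref{eq:Stokes}--\eqref{eq:bc}, with no smallness assumption. Theorem \ref{thm:wedge} gives a self-similar solution for a wedge of every angle. Theorem \ref{thm:drop} shows that the Riemann map of any smooth simply connected drop obeys uniform analytic bounds for as long as the solution exists. Consequently the only possible singularities are self-contact and inward cusps. Theorem \ref{thm:examples} shows that both occur, and gives a class of global solutions that includes arbitrarily thin necks.

We take our ansatz for the wedge from \cite{AgPa25}. There the Riemann map is assumed to be self-similar, with a scaling exponent in the conformal variable that is dictated by the angle. The profile equation then becomes explicit, and its linear part reduces to a first order ODE that can be solved exactly. Our problem also contains an exactly solvable first order equation. The difference is that we do not linearize around the flat interface. We freeze one holomorphic function $I$ with positive real part, and what remains is a linear transport equation for every angle. The sign of $\Real I$ then does the work of the small parameter.

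The transport structure itself is known from the theory of exact solutions. It is a form of Hopper's equation \cite{Ho90}, written in terms of moments in the conformal plane in \cite{CuHoKi97, CrTa98}. The resulting outward motion of complex singularities was observed in \cite{TaVa95}, and a relation with the Loewner equation is studied in \cite{Kl95}. The difficulty in using it for general data is that the equation degenerates when the derivative of the Riemann map is small on the boundary, and no lower bound for this derivative is available. We avoid the boundary altogether. The transport moves the area measure into the interior, and there a reproducing formula recovers the map from the measure.

In Section \ref{sec:prelim} we fix notation and write the problem in conformal coordinates. Section \ref{sec:main} contains the main results. The self-similar system is set up in Section \ref{sec:selfsimilar}. In Section \ref{sec:linear} we solve the two transport equations, and in Section \ref{sec:nonlinear} we prove Theorems \ref{thm:wedge} and \ref{thm:drop}. The examples are in the appendix.

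\section{Notation and Preliminaries}\label{sec:prelim}

We identify $\R^2$ with $\C$. The unit disc is $\D$, the right half plane is $\Pp$, and $dA$ is area measure. Powers $\zeta^a$ are principal values. We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. For wedges the constant depends only on the angle, and for drops it is universal. The boundary is oriented with the fluid on its left, so the unit tangent is $\tau=in$ and $\partial_s\tau=-\kappa n$.

We use Koebe's inequalities \cite{Po92}: if $Z$ is univalent in $\D$ and $|w|=r<1$, then
\begin{align}\label{eq:Koebe}
\frac{|Z(w)-Z(0)|}{|Z'(0)|}\le \frac{r}{(1-r)^2},\qquad \frac{|Z'(w)|}{|Z'(0)|}\ge\frac{1-r}{8},
\end{align}
and $Z'(w)/Z'(0)=1+O(r)$ for $r\le 1/2$.

A \emph{smooth drop} is a bounded domain whose boundary is a smooth simple closed curve. The velocity in a drop is determined up to a rigid motion, which we fix by $\int u\,dA=\int\curl u\,dA=0$. The area and the centroid are then constant in time. We need the following form of the local theory.

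\begin{thm}[\cite{GuPr97, EsPr06}]\label{thm:local}
Every smooth drop is the initial state of a unique smooth solution of \eqref{eq:Stokes}--\eqref{eq:bc}, defined on a maximal interval $[0,T)$. If a sequence of smooth drops converges in $C^\infty$ to a smooth drop, then their existence times are bounded below.
\end{thm}

Next we recall the classical Goursat representation.

\begin{lem}\label{lem:Goursat}
Let $\Omega$ be simply connected, with smooth connected boundary. A smooth pair $(u,p)$ satisfies \eqref{eq:Stokes} and the first condition in \eqref{eq:bc} if and only if
\[
2u=F-z\overline{F'}-\overline{G},\qquad p=-2\Real F'
\]
for holomorphic functions $F,G$, smooth up to the boundary, such that
\begin{align}\label{eq:Goursat}
F+z\overline{F'}+\overline{G}=-n\qquad\text{on }\partial\Omega .
\end{align}
In this case $u=F+n/2$ on $\partial\Omega$.
\end{lem}

\begin{proof}
The momentum equation says that $\frac12(-p+i\curl u)$ is holomorphic. Call it $F'$. Then $\partial_z(2u-F+z\overline{F'})=0$, which defines $G$. The left hand side of the first condition in \eqref{eq:bc} equals
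\[
2(\partial_{\bar z}u)\bar n-pn=-i\partial_s\big(F+z\overline{F'}+\overline G\big),
\]
and the right hand side equals $i\partial_s n$. This gives \eqref{eq:Goursat} up to a constant. We remove the constant by replacing $(F,G)$ with $(F+c,G+\bar c)$, which does not change $u$. Each step can be reversed.
\end{proof}

Now consider a smooth solution starting from a drop. The kinematic condition reads
\begin{align}\label{eq:V}
V=\Real(F\bar n)+\tfrac12 .
\end{align}
Hence a solution of $\dot z_0=F(z_0,t)$ that starts in the fluid stays in the fluid. Let $Z(\cdot,t):\D\to\Omega(t)$ be the Riemann map with $Z(0,t)=z_0(t)$ and $Z'(0,t)>0$. Then $Z_t-F\circ Z$ vanishes at the origin, so
\begin{align}\label{eq:Zt}
Z_t=F\circ Z+\zeta I Z'
\end{align}
with $I(\cdot,t)$ holomorphic in $\D$ and smooth up to the boundary. Since $n=\zeta Z'/|Z'|$ and $V=\Real(Z_t\bar n)$, condition \eqref{eq:V} becomes
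\begin{align}\label{eq:ReI}
\Real I=\frac{1}{2|Z'|}\qquad\text{on }\partial\D .
\end{align}
We define the measure $d\mu_t=\frac1\pi|Z'(\cdot,t)|^2dA$ on $\D$. The next lemma is the moment form of Hopper's equation \cite{Ho90, CuHoKi97}.

\begin{lem}\label{lem:moments}
If $H(\zeta,t)$ is holomorphic in $\zeta\in\D$ and smooth up to the boundary, then
\[
\frac{d}{dt}\int H\,d\mu_t=\int (H_t-\zeta IH')\,d\mu_t .
\]
\end{lem}

\begin{proof}
By \eqref{eq:Goursat} we have $1=n\bar n=-n(\bar F+\bar zF'+G)$. Hence \eqref{eq:V} gives $2V=F\bar n-(\bar zF'+G)n$. Let $h=H\circ Z^{-1}$. By Green's formula,
\[
\int_{\partial\Omega}hV\,ds=\int_\Omega (hF)'\,dA-\int_\Omega hF'\,dA=\int_\Omega Fh'\,dA .
\]
Therefore $\frac{d}{dt}\int_\Omega h\,dA=\int_\Omega(h_t+Fh')\,dA$. Finally $(h_t+Fh')\circ Z=H_t-\zeta IH'$ by \eqref{eq:Zt}.
\end{proof}

\section{Main results}\label{sec:main}

We call a solution self-similar if
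\[
\Omega(t)=t\,\Omega(1),\qquad u(z,t)=u(z/t,1),\qquad p(z,t)=t^{-1}p(z/t,1).
\]
The wedge of angle $a\pi$ is the image of $\Pp$ under $\zeta^a$. As in \cite{AgPa25}, we scale the conformal variable so that this map is invariant. Thus we look for Riemann maps of the form
\begin{align}\label{eq:ansatz}
Z(\zeta,t)=t\,\eta(t^{-1/a}\zeta),\qquad\zeta\in\Pp .
\end{align}

\begin{thm}\label{thm:wedge}
For every $a\in(0,2)$ there is a self-similar solution of \eqref{eq:Stokes}--\eqref{eq:bc} for $t>0$ with $\Omega(t)=Z(\Pp,t)$, where $Z$ has the form \eqref{eq:ansatz}, such that
\begin{enumerate}
\item The profile $\eta$ is holomorphic near $\overline{\Pp}$, and it is injective with $\eta'\ne0$ on $\overline{\Pp}$. In particular $\partial\Omega(t)$ is a simple analytic curve.
\item We have $|\nabla u(z,t)|+|p(z,t)|\lesssim (t+|z|)^{-1}$ in $\Omega(t)$.
\item For $\zeta\in\overline{\Pp}$ we have $|Z(\zeta,t)-\zeta^a|\lesssim t\log(2+t^{-1/a}|\zeta|)$. In particular $\Omega(t)$ converges to the wedge of angle $a\pi$ as $t\to0^+$.
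\end{enumerate}
\end{thm}

Statement (2) says that the flow is not driven by a stress at infinity. We work in the frame in which the tip is at rest. For drops we may assume by scaling that the area is $\pi$.

\begin{thm}\label{thm:drop}
Let $\Omega(0)$ be a smooth drop of area $\pi$, and let $Z$ be as in Section \ref{sec:prelim}, on the maximal interval $[0,T)$. Set
\[
m=\max_{\overline\D}|Z'(\cdot,0)|,\qquad R(t)=\cosh^2\Big(\frac{t}{18m}\Big).
\]
For $0<t<T$ the map $Z(\cdot,t)$ extends holomorphically to $|\zeta|<R(t)$, and
\begin{align}\label{eq:mainbound}
|Z'(\zeta,t)|\lesssim m^4\Big(1-\frac1{R(t)}\Big)^{-1}\Big(1-\frac{|\zeta|}{R(t)}\Big)^{-2}.
\end{align}
Moreover, one of the following holds.
\begin{enumerate}
\item $T=\infty$, and $Z'(\cdot,t)=1+O(1/R(t))$ on $|\zeta|\le2$ as $t\to\infty$. Thus the drop converges exponentially to a unit disc.
\item $T\lesssim m$. Every sequence $t_j\uparrow T$ has a subsequence along which $Z(\cdot,t_j)$ converges uniformly on a neighborhood of $\overline\D$. Each limit $Z_*$ is univalent in $\D$, and either $Z_*(\xi_1)=Z_*(\xi_2)$ for two distinct points of $\partial\D$ (self-contact), or $Z_*'(\xi)=0$ for some $\xi\in\partial\D$ (cusp).
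\end{enumerate}
\end{thm}

In case (2) the limiting fluid region $Z_*(\D)$ is connected and has area $\pi$, so the drop does not pinch off. Its boundary is a finite union of analytic arcs. Since $Z_*$ is univalent, a zero of $Z_*'$ on $\partial\D$ is simple, and the fluid angle there is $2\pi$. So no corner is formed. The last theorem shows that the classification cannot be shortened.

\begin{thm}\label{thm:examples}
\begin{enumerate}
\item Let $\Omega(0)$ be a smooth drop which is symmetric about the real axis. Suppose there is a positive measure $\lambda$, compactly supported in $\Omega(0)\cap\R$, such that $\int_{\Omega(0)}h\,dA=\int h\,d\lambda$ for all bounded holomorphic $h$. Then $T=\infty$.
\item There are analytic drops which form cusps in finite time, with unbounded curvature. There are also analytic drops which reach self-contact in finite time without a cusp.
\end{enumerate}
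\end{thm}

The class in (1) contains all ellipses. It also contains the ovals $Z=\zeta/(1-q\zeta^2)$, $0<q<1$, whose neck is arbitrarily thin relative to the drop as $q\to1$. We do not prove uniqueness in Theorem \ref{thm:wedge}, and we do not continue solutions past the time $T$.

\section{Equation for Self-Similarity}\label{sec:selfsimilar}

For $a=1$ the half plane at rest proves Theorem \ref{thm:wedge}. From now on $a\in(0,1)\cup(1,2)$, and we set
\[
c_a=\frac{\sin\pi a}{\pi},\qquad g_0(\zeta)=a\zeta^{a-1},\qquad N_0(x)=\tfrac12x^{2a}.
\]
Note that $N_0'/g_0=x^a$ and $|c_a|<a$. The unknowns are the derivative $g=\eta'$ of the profile, a function $N$ on $[0,\infty)$, and a holomorphic function $I$ on $\Pp$. The function $I$ is the analogue of the one in \eqref{eq:Zt}, and $N$ encodes the jump of $\eta$ across the negative real axis. Given a constant $\gamma>0$, we consider the system
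\begin{gather}
g(\zeta)=g_0(\zeta)+c_a\int_0^\infty\Big(\frac{N'(x)}{g(x)}-x^a\Big)\frac{dx}{(\zeta+x)^2},\qquad \zeta\in\C\setminus(-\infty,0],\label{eq:g}\\
\big(x-aI(x)\big)N'(x)=2aN(x),\qquad x>0,\label{eq:N}\\
I(\zeta)=\frac\gamma\pi\int_0^\infty\frac{\zeta}{\zeta^2+y^2}\,\frac{dy}{|g(iy)|},\qquad\zeta\in\Pp.\label{eq:I}
\end{gather}
The constant $\gamma$ is the surface tension and can be scaled out. Indeed, if $\ell=\gamma^{1/a}$, then
\begin{align}\label{eq:rescale}
\ell^{1-a}g(\ell\,\cdot),\qquad \ell^{-2a}N(\ell\,\cdot),\qquad \ell^{-1}I(\ell\,\cdot)
\end{align}
solve the system with $\gamma=1$.

We will use a second form of \eqref{eq:g}. Recall that $\int_0^\infty x^b(1+x)^{-2}dx=\pi b/\sin\pi b$ for $|b|<1$, and that this remains true for $1<b<2$ if we subtract $x^{b-2}$ from the integrand. Hence, if $\sigma(x)$ denotes the density that stands in the place of $N'/g$, the right hand side of \eqref{eq:g} equals
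\begin{align}
&c_a\int_0^\infty\frac{\sigma(x)\,dx}{(\zeta+x)^2}&&\text{if }a<1,\label{eq:gconvex}\\
&|c_a|\int_0^\infty\frac{x^a-\sigma(x)}{x^2}\,dx+|c_a|\int_0^\infty\Big(\frac1{x^2}-\frac1{(\zeta+x)^2}\Big)\sigma(x)\,dx&&\text{if }a>1.\label{eq:gconcave}
\end{align}

\begin{prop}\label{prop:reduction}
Let $(g,N,I)$ solve \eqref{eq:g}--\eqref{eq:I} with $\gamma=1$. Assume that
\begin{enumerate}
\item $N$ is locally absolutely continuous and vanishes on $[0,x_0]$ for some $x_0>0$;
\item $g>0$ on $(0,\infty)$, and $N'/g-x^a$ is bounded for large $x$;
\item $\eta(\zeta)=\int_0^\zeta g$ is injective on $\overline{\Pp}$, and $g\ne0$ there.
\end{enumerate}
Then $\eta$ is the profile of a solution as in Theorem \ref{thm:wedge}.
\end{prop}

\begin{proof}
By \eqref{eq:gconvex} and \eqref{eq:gconcave}, $g$ is holomorphic in $\C\setminus(-\infty,-x_0]$. Assumption (2) and \eqref{eq:g} give
\begin{align}\label{eq:gasymp}
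g(\zeta)=g_0(\zeta)+O(1/|\zeta|)\qquad\text{for }|\zeta|\ge1,\ |\arg\zeta|\le3\pi/4 .
\end{align}
This proves statements (1) and (3) of the theorem. By \eqref{eq:I}, $I$ is smooth up to the imaginary axis, and $\Real I=1/(2|g|)$ there. Let $\eta^*(\zeta)=\eta(-\zeta)$, and define
\[
Y(\zeta)=\int_0^\zeta g\,\eta^*,\qquad W=2Y+\Big(I-\frac\zeta a\Big)Y'.
\]
These functions are holomorphic in $\Pp\setminus[x_0,\infty)$.

We first show that $W$ is holomorphic in all of $\Pp$. Fix $X>x_0$ and let
\[
\Ccal f(\zeta)=c_a\int_{x_0}^X\frac{f(x)}{\zeta-x}\,dx .
\]
We write $\equiv$ for equality modulo functions holomorphic in $\Pp\cap\{|\zeta|<X\}$. If $h$ is holomorphic in $\Pp$, then $h\,\Ccal f\equiv\Ccal(hf)$. Integrating \eqref{eq:gconvex} or \eqref{eq:gconcave} gives $\eta^*\equiv\Ccal(N'/g)$, so $Y'\equiv\Ccal N'$. As $N(x_0)=0$, we also have $Y\equiv\Ccal N$. Therefore by \eqref{eq:N}
\[
W\equiv\Ccal\big(2N+(I-x/a)N'\big)=0 .
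\]

We can now define holomorphic functions on $\Omega=\eta(\Pp)$ by
\[
F\circ\eta=\eta+\Big(I-\frac\zeta a\Big)g,\qquad G\circ\eta=-\frac{W'}{g}.
\]
On the imaginary axis we have $n=-g/|g|$, $\eta^*=\bar\eta$ and $(\eta^*)'=-\bar g$. Since $((I-\zeta/a)g)'=(F'\circ\eta-1)g$ and $\bar I=1/|g|-I$, we find on the boundary
\[
\frac{W'}{g}=\bar z\,(1+F')-\Big(I-\frac\zeta a\Big)\bar g,\qquad \bar F=\bar z-\bar n-\Big(I-\frac\zeta a\Big)\bar g .
\]
Subtracting these identities gives the conjugate of \eqref{eq:Goursat}. So Lemma \ref{lem:Goursat} yields a Stokes flow $(u,p)$ in $\Omega$ with the required boundary stress. Moreover
\[
u\cdot n=\Real(F\bar n)+\tfrac12=z\cdot n-|g|\Real I+\tfrac12=z\cdot n,
\]
which is the kinematic condition for $\Omega(t)=t\Omega$.

It remains to prove statement (2) at $t=1$. By \eqref{eq:gasymp} and Cauchy's estimates, the $j$-th derivative of $1/|g(iy)|$ is $O(|y|^{1-a-j})$ at infinity. As $|1-a|<1$, the usual estimates for Cauchy integrals give $I^{(j)}=O(|\zeta|^{1-a-j})$ in $\overline{\Pp}$ for every $j$. The function $\eta-\zeta g/a$ vanishes for $\eta=\zeta^a$. Hence $(F\circ\eta)^{(j)}=O(|\zeta|^{-j})$ for $j=1,2$, and so $F'=O(|z|^{-1})$ and $F''=O(|z|^{-2})$. Also $\kappa=O(|z|^{-1})$. Differentiating \eqref{eq:Goursat} along the boundary, we get $G'=O(|z|^{-1})$ on $\partial\Omega$.

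Next, \eqref{eq:g} shows that $|W|\lesssim(1+|\zeta|)^j(1+|\Imag\zeta|^{-j})$ in $\Pp$ for some $j$. The last factor can be dropped, because $\log|W|$ is subharmonic and $\log|\Imag\zeta|$ is locally integrable. Thus $G'\circ\eta$ has polynomial growth in $|\arg\zeta|\le\pi/4$ by Cauchy's estimates, and in the rest of $\overline{\Pp}$ by the bounds on $g$ and $I$. The Phragm\'en--Lindel\"of principle, applied to $(1+\zeta)^aG'\circ\eta$, gives $G'=O(|z|^{-1})$ in $\Omega$. Since $|\nabla u|+|p|\lesssim|F'|+|zF''|+|G'|$, the proof is complete.
\end{proof}

\section{Linear Analysis}\label{sec:linear}

In this section we regard $I$ as given. Then \eqref{eq:N} and Lemma \ref{lem:moments} are linear, and we solve them exactly.

\subsection{Transport on the Half Line}

Define the weight
\[
\omega(x)=(1+x)^{1-a}\ \text{ if }a<1,\qquad\omega(x)=x^{1-a}\ \text{ if }a>1 .
\]
Let $\Ical$ be the set of holomorphic functions $I$ on $\Pp$ such that $\Real I\ge0$ and, on $(0,\infty)$, $I$ is real with $I\le\omega$. This set is convex, and it is compact under locally uniform convergence.

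For $I\in\Ical$ let $k(x)=aI(x)/x$. By the Herglotz representation, $k(x)=\int(x^2+y^2)^{-1}d\varsigma(y)$ for a positive measure $\varsigma$. So $k$ is strictly decreasing unless $I\equiv0$. There is $L=L(a)\ge1$ such that $k(x)\le1/2$ and $k(x)\lesssim x^{-a}$ for $x\ge L$. Let $x_0=\inf\{x>0:k(x)<1\}$. We define $N=0$ on $[0,x_0]$ and
\begin{align}\label{eq:Nformula}
N(x)=N_0(x)\exp\Big(-2a\int_x^\infty\frac{k(y)}{1-k(y)}\,\frac{dy}{y}\Big)\qquad\text{for }x>x_0 .
\end{align}

\begin{prop}\label{prop:N}
The function $N$ is locally absolutely continuous and solves \eqref{eq:N}. The following hold uniformly for $I\in\Ical$.
\begin{enumerate}
\item $N/N_0$ is nondecreasing. In particular $N(2x)\ge4^aN(x)$.
\item $0\le N_0-N\lesssim x^a$ on $(0,\infty)$, and $N<N_0$ unless $I\equiv0$.
\item For $x\ge L$ we have $N'\approx N_0'$ and $N'/N_0'=1+O(x^{-a})$.
\item If $I_j\to I$ in $\Ical$, then $N_j'\,dx\to N'\,dx$ weakly on bounded intervals.
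\end{enumerate}
\end{prop}

\begin{proof}
If $x_0>0$, the integral in \eqref{eq:Nformula} diverges as $x\downarrow x_0$, because $k$ is smooth and $k(x_0)=1$. If $x_0=0$, then $N\le N_0$ tends to zero at the origin. Thus $N$ is continuous, nondecreasing and smooth away from $x_0$. For $x>x_0$ we have $N'/N=2a/(x(1-k))$, which is \eqref{eq:N}. Statements (1)--(3) follow from these two formulas and the bounds on $k$. Finally $N_j(x)\to N(x)$ for every $x\neq x_0$ by dominated convergence, and this gives (4).
\end{proof}

\subsection{Transport in the Disc}

We now take a solution as in Theorem \ref{thm:drop}. Note that $\mu_t$ is a probability measure and that $m\ge1$. Let $\varphi_t$ be the flow of
\begin{align}\label{eq:flow}
\partial_t\varphi_t=-\varphi_t\,I(\varphi_t,t),\qquad\varphi_0(\zeta)=\zeta .
\end{align}
Since $\Real I>0$, each $\varphi_t$ is a holomorphic map of $\overline\D$ into itself, and $\varphi_t(0)=0$. Let $\nu_t$ be the image of $\mu_0$ under $\varphi_t$.

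\begin{prop}\label{prop:transport}
For every function $H$ which is harmonic in $\D$ and continuous on $\overline\D$,
\begin{align}\label{eq:transport}
\int H\,d\mu_t=\int H\,d\nu_t .
\end{align}
\end{prop}

\begin{proof}
By density and conjugation we may assume that $H$ is a polynomial in $\zeta$. For $t'\le t$, let $\varphi_{t',t}$ be the flow of \eqref{eq:flow} from time $t'$ to time $t$. The function $\widetilde H(\cdot,t')=H\circ\varphi_{t',t}$ solves $\partial_{t'}\widetilde H=\zeta I\widetilde H'$. By Lemma \ref{lem:moments}, $\int\widetilde H(\cdot,t')\,d\mu_{t'}$ does not depend on $t'$.
\end{proof}

The next proposition gives bounds that do not depend on $I$.

\begin{prop}\label{prop:apriori}
For $0\le t<T$ and $\zeta\in\D$ we have
\begin{enumerate}
\item $|Z'(\zeta,t)|^2\le18m^2/(1-|\zeta|)$;
\item $Z'(0,t)\gtrsim m^{-4}$;
\item $|\varphi_t(\zeta)|\le1/R(t)$.
\end{enumerate}
\end{prop}

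\begin{proof}
We prove the statements in order.

(1) If $H\ge0$ in \eqref{eq:transport}, then the mean value property gives
\[
\int H\,d\mu_t=\int H\circ\varphi_t\,d\mu_0\le\frac{m^2}{\pi}\int_\D H\circ\varphi_t\,dA=m^2H(0).
\]
By Fatou's lemma this also holds for the Poisson kernel $H(w)=(1-|w|^2)/|\xi-w|^2$, where $|\xi|=1$. Write $\zeta=(1-y)\xi$. On the disc $B$ with center $\zeta$ and radius $y/2$ we have $H\ge2/(9y)$. Since $|Z'|^2$ is subharmonic,
\[
\frac{y^2}{4}|Z'(\zeta,t)|^2\le\mu_t(B)\le\frac{9y}{2}m^2 .
\]

(2) As the area is $\pi$, we have $\sup_\D|Z-Z(0,t)|\ge1$. Use \eqref{eq:Koebe} on $|\zeta|\le1-y$ and integrate (1) along radii outside this disc. We get
\[
1\le y^{-2}Z'(0,t)+2\sqrt{18\,y}\;m\qquad\text{for all }0<y<1 .
\]
The choice $y=1/(288m^2)$ gives $Z'(0,t)\ge y^2/2$.

(3) The function $1/|Z'|$ is subharmonic. Hence \eqref{eq:ReI} and (1) imply
\[
\Real I(\zeta,t)\ge\frac1{2|Z'(\zeta,t)|}\ge\frac{\sqrt{1-|\zeta|}}{9m}.
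\]
For $\zeta\ne0$, the function $\beta(t)=\sqrt{1-|\varphi_t(\zeta)|}$ is positive and therefore satisfies $\beta'\ge(1-\beta^2)/(18m)$. Thus $\beta(t)\ge\tanh(t/(18m))$, which is the claim.
\end{proof}

\section{The Full Nonlinear Equation}\label{sec:nonlinear}

\subsection{Existence of the Profile}

We solve \eqref{eq:g}--\eqref{eq:I} with the Schauder--Tychonoff theorem. The unknowns are $I\in\Ical$ and a function $v$, which stands for $g$ on the positive axis. Let $\Vcal$ be the set of continuous functions $v$ on $(0,\infty)$ such that
\begin{align*}
&g_0(x)\le v(x)\le g_0(x)+K/x&&\text{if }a>1,\\
&c_1(1+x)^{a-1}\le v(x)\le K(x^{-2}+x^{a-1})\ \text{ and $v$ is nonincreasing}&&\text{if }a<1 .
\end{align*}
The constants $c_1$ and $K$ are chosen below and depend only on $a$. Given $(v,I)\in\Vcal\times\Ical$, let $N$ be as in \eqref{eq:Nformula} and let $\sigma=N'/v$. We define $g$ to be the right hand side of \eqref{eq:g}, with $\sigma$ in place of $N'/g$.

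\begin{prop}\label{prop:concave}
Let $a>1$ and let $K$ be large. Then $\sigma-x^a$ is bounded on $[L,\infty)$, the restriction of $g$ to $(0,\infty)$ lies in $\Vcal$, and $|g(iy)|\approx g(y)\gtrsim1/\omega(y)$ for $y>0$. If $I\not\equiv0$, then $\Real g\ge g(0)>0$ on $\overline{\Pp}$.
\end{prop}

\begin{proof}
The first claim follows from Proposition \ref{prop:N} (3), since $v/g_0=1+O(x^{-a})$. For $\xi\ge0$ write
\[
\frac{g(\xi)-g_0(\xi)}{|c_a|}=\int_0^\infty\frac{N_0'-N'}{g_0\,(\xi+x)^2}\,dx+\int_0^\infty\frac{v-g_0}{v\,g_0}\,\frac{N'}{(\xi+x)^2}\,dx=:J_1+J_2 .
\]
The function $\chi(x)=1/(g_0(x)(\xi+x)^2)$ satisfies $0<-\chi'\lesssim\chi/x$. Integrating by parts, we get $J_1=\int(-\chi')(N_0-N)\,dx$. By Proposition \ref{prop:N} (2), $0\le J_1\lesssim1/\xi$, and $J_1>0$ if $I\not\equiv0$. Next, $1/(xg_0^2(\xi+x)^2)$ is decreasing and $N\le N_0$. Hence
\[
0\le J_2\le K\int_0^\infty\frac{N'\,dx}{xg_0^2(\xi+x)^2}\le K\int_0^\infty\frac{N_0'\,dx}{xg_0^2(\xi+x)^2}=\frac{K}{a\xi}.
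\]
Since $|c_a|<a$, we obtain $0\le g(\xi)-g_0(\xi)\le K/\xi$ when $K$ is large.

Now we use \eqref{eq:gconcave}, in which the first term is $g(0)\ge0$. For $\zeta\in\overline{\Pp}$ the kernel $x^{-2}-(\zeta+x)^{-2}$ has nonnegative real part, so $\Real g\ge g(0)$. For $\zeta=iy$ the kernel lies in the first quadrant, and its modulus is comparable to $x^{-2}-(x+y)^{-2}$. Hence $|g(iy)|\approx g(y)\ge g_0(y)$.
\end{proof}

\begin{prop}\label{prop:convex}
Let $a<1$. There is $c_2>0$, independent of $c_1$ and $K$, such that
\begin{align}\label{eq:gv}
g(x)v(x)\ge c_2\,x^{2a-2}\qquad\text{for }x\ge L .
\end{align}
Fix $c_1<\sqrt{c_2}\,L^{a-1}$ and let $K$ be large. Then $\max\{g(x),c_1(1+x)^{a-1}\}$ lies in $\Vcal$, and $|g(iy)|\approx g(y)\gtrsim1/\omega(y)$ for $y>0$.
\end{prop}

\begin{proof}
By \eqref{eq:gconvex}, $g$ is positive and decreasing on $(0,\infty)$. Since $v$ is nonincreasing,
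\[
g(x)\ge\frac{c_a\,(N(2x)-N(x))}{9x^2\,v(x)},
\]
and \eqref{eq:gv} follows from Proposition \ref{prop:N} (3). Splitting the integral \eqref{eq:gconvex} at $L$ and using the lower bound on $v$, we get $g(x)\lesssim c_1^{-1}(x^{-2}+x^{a-1})$. This determines $K$. The upper bound on $v$ and \eqref{eq:gv} then give $g(x)\gtrsim x^{a-1}$ for $x\ge L$. By monotonicity $g\gtrsim1/\omega$ on $(0,\infty)$.

The bound $|g(iy)|\le2g(y)$ is clear. For the converse let $S=\int_y^{2y}\sigma\,dx$. Proposition \ref{prop:N} (1) and the monotonicity of $v$ give
\[
\int_0^y\sigma\,dx\le\frac{N(y)}{v(y)}\lesssim\frac{N(2y)-N(y)}{v(y)}\le S .
\]
On the other hand,
\[
|g(iy)|\ge-\Imag g(iy)=c_a\int_0^\infty\frac{2xy\,\sigma(x)}{(x^2+y^2)^2}\,dx\gtrsim\frac S{y^2}.
\]
So the part $x\le y$ of the integral \eqref{eq:gconvex} is $O(|g(iy)|)$, both for $\zeta=iy$ and for $\zeta=y$. It follows that the part $x\ge y$ is $O(|g(iy)|)$ for $\zeta=iy$. In this part $(x+iy)^{-2}$ lies in the fourth quadrant, so there is no cancellation, and $\int_y^\infty x^{-2}\sigma\,dx\lesssim|g(iy)|$. Adding the two parts, we get $g(y)\lesssim|g(iy)|$.
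\end{proof}

\begin{thm}\label{thm:fixedpoint}
If $\gamma>0$ is small, then \eqref{eq:g}--\eqref{eq:I} has a solution with $I\in\Ical$, $g|_{(0,\infty)}\in\Vcal$, $N$ given by \eqref{eq:Nformula}, and $x_0>0$.
\end{thm}

\begin{proof}
Define a map $(v,I)\mapsto(\tilde v,\tilde I)$ as follows. Let $\tilde I$ be the right hand side of \eqref{eq:I}. Let $\tilde v=g$ if $a>1$, and $\tilde v=\max\{g,c_1(1+x)^{a-1}\}$ if $a<1$. By the last two propositions, $\tilde v\in\Vcal$ and
\[
\tilde I(x)\lesssim\gamma\int_0^\infty\frac{x\,\omega(y)}{x^2+y^2}\,dy\lesssim\gamma\,\omega(x).
\]
So $\tilde I\in\Ical$ if $\gamma$ is small.

We give $\Vcal\times\Ical$ the topology of locally uniform convergence. The mass of $\sigma$ on $(0,\epsilon)$ tends to zero uniformly as $\epsilon\to0$. On $[L,\infty)$ we have $\sigma\lesssim x^a$ if $a<1$, and $|\sigma-x^a|\lesssim1$ if $a>1$. Therefore the functions $g$ form a normal family in $\C\setminus(-\infty,0]$, and by Proposition \ref{prop:N} (4) they depend continuously on $(v,I)$. By dominated convergence so does $\tilde I$. The Schauder--Tychonoff theorem now gives a fixed point. Clearly $I\not\equiv0$ at this fixed point.

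Suppose $a>1$. Then $v=g$, so the system is satisfied. By \eqref{eq:gconcave}, $g$ is increasing on $(0,\infty)$, so $|g(iy)|\lesssim1$ for $y\le2$. Thus \eqref{eq:I} gives $I(x)\gtrsim\gamma$ for $x\le1$. Hence $k(x)\to\infty$ as $x\to0$, and $x_0>0$.

Suppose $a<1$. Since $v\ge g$, \eqref{eq:gv} gives $v(x)\ge\sqrt{c_2}\,x^{a-1}$ for $x\ge L$, and hence $v\ge\sqrt{c_2}\,L^{a-1}$ on $(0,L]$. By the choice of $c_1$ we have $v>c_1(1+x)^{a-1}$ everywhere. So $v=g$, and the system is satisfied. Now let $\Sigma(X)=\int_0^X\sigma\,dx$. For $x\le X$ we have $g(x)\ge c_a\Sigma(X)/(4X^2)$, and therefore
\[
N_0(X)\ge N(X)=\int_0^Xg\,\sigma\,dx\ge\frac{c_a\,\Sigma(X)^2}{4X^2}.
\]
Thus $\Sigma(X)\lesssim X^{1+a}$, and \eqref{eq:gconvex} gives $|g(iy)|\approx g(y)\lesssim y^{a-1}$. By \eqref{eq:I} we get $I(x)\gtrsim\gamma x^{1-a}$. Again $k(x)\to\infty$ as $x\to0$, and $x_0>0$.
\end{proof}

\subsection{Behavior at Infinity}

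For $a>1$ the asymptotics of $g$ are built into the set $\Vcal$. For $a<1$ we only know so far that $g\approx g_0$ on $[L,\infty)$.

\begin{prop}\label{prop:rate}
If $a<1$, the solution of Theorem \ref{thm:fixedpoint} satisfies $g/g_0=1+O(x^{-a})$ as $x\to\infty$.
\end{prop}

\begin{proof}
Define
\[
\Ecal f(x)=\frac{c_a}{a}\int_0^\infty\frac{x^{1-a}y^a}{(x+y)^2}f(y)\,dy .
\]
This is a multiplicative convolution with a strictly positive kernel. We have $\Ecal1=1$ and $\Ecal(y^{-a})=(c_a/a)x^{-a}\le x^{-a}$. Let $e=g_0/g-1$ on $[L,\infty)$ and $e=0$ on $(0,L)$. Then $1+e\approx1$. Dividing \eqref{eq:gconvex} by $g_0$ and using Proposition \ref{prop:N} (3), we obtain
\begin{align}\label{eq:e}
\frac1{1+e}=\Ecal(1+e)+O(x^{-a})\qquad\text{for }x\ge L .
\end{align}

We first show that $e\to0$ at infinity. Let $\alpha\le\beta$ be the lower and upper limits of $1+e$. As $\Ecal$ is an average, \eqref{eq:e} gives $1/\beta\ge\alpha$ and $1/\alpha\le\beta$. So $\alpha\beta=1$. Choose $x_j\to\infty$ with $1+e(x_j)\to\beta$. Then $\Ecal(1+e)(x_j)\to\alpha$. Since $|xg'|\le2g$, a subsequence of the functions $1+e(x_j\,\cdot)$ converges locally uniformly on $(0,\infty)$. The limit is at least $\alpha$, and its average against a strictly positive kernel is $\alpha$. So it is identically $\alpha$. Its value at $1$ is $\beta$, and hence $\alpha=\beta=1$.

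Now let $r=e+\Ecal e$. By \eqref{eq:e}, $|r|\lesssim e^2+x^{-a}$ on $(0,\infty)$. With $Q=(1-\Ecal)/2$ we have
\[
e=Q^2e+\tfrac12(1+Q)r .
\]
The operator $Q^2=(1-2\Ecal+\Ecal^2)/4$ is convolution with a signed measure. The kernels of $\Ecal$ and $\Ecal^2$ are both strictly positive, so they partially cancel. Hence convolution with the total variation of this measure multiplies each of the functions $1$ and $x^{-a}$ by a factor at most $\theta<1$. For $0<\epsilon\le1$ consider the norm
\[
\|f\|_\epsilon=\sup_{x>0}\frac{|f(x)|}{\epsilon+x^{-a}},
\]
which is finite for $f=e$. We obtain $(1-\theta)\|e\|_\epsilon\le\|r\|_\epsilon$. Since $e\to0$, for every $\delta>0$ we have $\|r\|_\epsilon\le\delta\|e\|_\epsilon+C_\delta$, with $C_\delta$ independent of $\epsilon$. Taking $\delta$ small and letting $\epsilon\to0$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wedge}]
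Take the solution of Theorem \ref{thm:fixedpoint}. We check the assumptions of Proposition \ref{prop:reduction}, which are invariant under \eqref{eq:rescale}. The first holds because $x_0>0$. The second follows from Propositions \ref{prop:N}, \ref{prop:concave} and \ref{prop:rate}.

For the third, note that a difference quotient of $\eta$ is the mean of $g$ over a segment. If $a>1$, then $\Real g>0$ on $\overline{\Pp}$, so $\eta$ is injective there. If $a<1$, then \eqref{eq:gconvex} shows that $g>0$ on $[0,\infty)$ and $\Imag g<0$ in the rest of the closed first quadrant. So $g\ne0$ and $\eta$ is injective on this quadrant. Moreover
\[
\eta(\zeta)=c_a\int_{x_0}^\infty\frac{\zeta\,\sigma(x)}{x(\zeta+x)}\,dx
\]
has positive imaginary part when $\Imag\zeta>0$. By reflection, $\eta$ is injective on $\overline{\Pp}$.
\end{proof}

\subsection{Regularity of Drops}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
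Fix $0<t<T$, and write $Z=Z(\cdot,t)$ and $R=R(t)$. For $\zeta\in\D$, the reproducing formula for the Bergman kernel gives
\[
Z'(\zeta)=\frac1\pi\int_\D\frac{Z'(w)}{(1-\bar w\zeta)^2}\,dA(w)=\int\frac{d\mu_t(w)}{\overline{Z'(w)}\,(1-\bar w\zeta)^2}.
\]
The last integrand is antiholomorphic in $w$ and continuous on $\overline\D$. So Proposition \ref{prop:transport} applies, and we obtain
\begin{align}\label{eq:representation}
Z'(\zeta)=\int\frac{d\nu_t(w)}{\overline{Z'(w)}\,(1-\bar w\zeta)^2}.
\end{align}
By Proposition \ref{prop:apriori} (3), $\nu_t$ is a probability measure supported in $|w|\le1/R$. On this set $|Z'(w)|\gtrsim m^{-4}(1-1/R)$, by \eqref{eq:Koebe} and Proposition \ref{prop:apriori} (2). Hence \eqref{eq:representation} extends $Z'$ to $|\zeta|<R$, and \eqref{eq:mainbound} follows.

If $R\ge4$, then $Z'(w)/Z'(0)=1+O(1/R)$ on the support of $\nu_t$. Thus \eqref{eq:representation} gives $Z'(0)Z'(\zeta)=1+O(1/R)$ for $|\zeta|\le2$. Taking $\zeta=0$ first, we conclude that
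\begin{align}\label{eq:round}
Z'(\zeta)=1+O(1/R)\qquad\text{for }|\zeta|\le2 .
\end{align}
Since the centroid is fixed, this proves (1) when $T=\infty$.

Now let $T<\infty$ and $t_j\uparrow T$. By \eqref{eq:mainbound}, and as the centroid is fixed, a subsequence of $Z(\cdot,t_j)$ converges locally uniformly in $|\zeta|<R(T)$ to a map $Z_*$. We have $Z_*'(0)>0$ by Proposition \ref{prop:apriori} (2), so $Z_*$ is univalent in $\D$ by Hurwitz's theorem. Suppose that $Z_*$ were injective on $\overline\D$ with nonvanishing derivative. Then $\Omega(t_j)$ would converge in $C^\infty$ to a smooth drop, and Theorem \ref{thm:local} would extend the solution beyond $T$. So there is self-contact or a cusp.

Finally, if $R(T)$ exceeded a universal constant, then \eqref{eq:round} would give $\Real Z_*'\ge1/2$ on $\overline\D$. This excludes both self-contact and cusps. Therefore $T\lesssim m$.
\end{proof}

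\section{Appendix}

Here we prove Theorem \ref{thm:examples}. By scaling, Theorem \ref{thm:drop} and \eqref{eq:representation} apply to drops of any area. Two remarks are used in both parts. First, \eqref{eq:transport} and \eqref{eq:representation} remain true if, in the definition of $\nu_t$, we replace $\mu_0$ by any measure that has the same integrals against harmonic functions. Second, suppose that a rotation or reflection preserves $\Omega(0)$ and fixes $z_0(0)$. By uniqueness it is a symmetry of the solution, and so $Z$ and $\varphi_t$ inherit it.

\begin{proof}[Proof of Theorem \ref{thm:examples} (1)]
Choose $z_0(0)$ real. Then $\varphi_t$ preserves $(-1,1)$, and $Z'(\cdot,t)>0$ on this interval. We replace $\mu_0$ by the pullback of $\lambda/\pi$, which is a positive measure on $(-1,1)$. By \eqref{eq:representation},
\[
Z(\zeta,t)-Z(0,t)=\int\frac{\zeta}{1-x\zeta}\,d\sigma_t(x),
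\]
where $\sigma_t$ is a positive measure on $[-1/R(t),1/R(t)]$ with mass $Z'(0,t)$. If $T<\infty$, a limit $Z_*$ has the same form, with a nonzero measure. For $\zeta=e^{i\alpha}$ with $0<\alpha<\pi$,
\[
\Imag\frac{\zeta}{1-x\zeta}=\frac{\sin\alpha}{|1-x\zeta|^2}>0,\qquad
\partial_\alpha\Real\frac{\zeta}{1-x\zeta}=-\frac{(1-x^2)\sin\alpha}{|1-x\zeta|^4}<0 .
\]
Also $Z_*'(\pm1)>0$. So $Z_*$ has neither self-contact nor a cusp, which contradicts Theorem \ref{thm:drop}.
\end{proof}

For the second part we use a central disc with four satellites. Rational solutions of this kind are due to Richardson \cite{Ri97}, and we claim no priority for the appearance of cusps among them. What we need to check is that the drop stays embedded until the cusp forms.

\begin{proof}[Proof of Theorem \ref{thm:examples} (2)]
For $0<q<1$ and $\lambda,B>0$ consider
\begin{align}\label{eq:family}
Z(\zeta)=B\zeta\Big(\lambda+\frac1{1-q\zeta^4}\Big)=B(1+\lambda)\,\zeta\,\frac{1-b\zeta^4}{1-q\zeta^4},\qquad b=\frac{q\lambda}{1+\lambda}.
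\end{align}
By the reproducing formula, we may replace $\mu_0$ by a mass $\lambda BZ'(0)$ at the origin and a mass $BZ'(q^{1/4})$ divided equally among the points $i^jq^{1/4}$. The flow $\varphi_t$ preserves this form and the two masses, and it strictly decreases $q$. By \eqref{eq:representation}, a solution that starts in the family \eqref{eq:family} stays in it. The ratio of the masses,
\[
\Lambda(\lambda,q)=\frac{\lambda(1+\lambda)}{\lambda+(1+3q^2)(1-q^2)^{-2}},
\]
is conserved. Note that $\Lambda$ is strictly increasing in $\lambda$, and that $q\to0$ if $T=\infty$.

On the arc $\zeta=e^{i\alpha}$ with $0<\alpha<\pi/4$, we have $\partial_\alpha|Z|<0$ and $0<\arg Z<3\pi/4$. Also $Z'(1)>0$. Let $y=4\sin^2(\pi/4-\alpha)$. A direct computation shows that $\sin(\pi/4-\arg Z)$ has the sign of
\[
\Pi(y)=d+(q-5b)y+by^2,\qquad d=\frac{(1+q)^2}{1+\lambda}\big(\lambda-\lambda_c(q)\big),\qquad\lambda_c(q)=\frac{3q-1}{(1+q)^2},
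\]
and that $Z'(e^{i\pi/4})$ is a positive multiple of $d$. By symmetry, $Z(\D)$ is a smooth drop if $\Pi>0$ on $[0,2]$, and $Z$ is not injective on $\partial\D$ if $\Pi$ is negative somewhere in $(0,2)$. In particular we have a smooth drop when $4bd>(q-5b)^2$, that is, when
\begin{align}\label{eq:disc}
4\lambda(1+q)^2\big(\lambda-\lambda_c(q)\big)>q(1-4\lambda)^2 .
\end{align}

For $q>1/3$ let $\Lambda_c(q)=\Lambda(\lambda_c(q),q)$. Then
\begin{gather*}
\Lambda_c=\frac{(3q-1)(q+5)(1-q)^2}{(1+q)^2(3q^2-4q+5)},\\
(\log\Lambda_c)'=\frac{6(q^2-10q+5)(3q^2+5)}{(1-q^2)(3q-1)(q+5)(3q^2-4q+5)}.
\end{gather*}
So $\Lambda_c$ has a strict maximum $\Lambda_*$ at $q_*=5-2\sqrt5$, and $\lambda_c(q_*)=1/4$. At this point
\[
(\log\Lambda_c)''=-36.13\ldots,\qquad\partial_\lambda\log\Lambda=4.535\ldots,\qquad\lambda_c'=0.957\ldots .
\]
Hence, on the level curve $\Lambda=\Lambda_*$, the two sides of \eqref{eq:disc} are asymptotic to $9.29\ldots(q-q_*)^2$ and $7.74\ldots(q-q_*)^2$ as $q\to q_*$. Thus \eqref{eq:disc} holds on this curve for $q_*<q\le q_0$, for some $q_0>q_*$.

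Start the flow from $q=q_0$ with $\Lambda=\Lambda_*$. The solution cannot pass $q_*$, where $d=0$, so $T<\infty$. By Theorem \ref{thm:drop} it cannot stop earlier, so $q\downarrow q_*$. In the limit $\Pi(y)=by^2$. The limiting boundary is therefore a simple curve with four cusps. The tangent reverses direction at each of them, so the curvature is unbounded as $t\uparrow T$.

Now start from $q=q_0$ with $\Lambda$ slightly smaller than $\Lambda_*$. This is still a smooth drop. As $q$ decreases along the level curve, $d$ first vanishes at some $q_1\in(q_*,q_0)$. There $\lambda=\lambda_c(q_1)>1/4$, so $q_1-5b<0$, and $\Pi(y)<0$ for small $y>0$. Hence the solution stops in finite time at a value $q>q_1$. At this value $d>0$, so $Z_*'\ne0$ on $\partial\D$, and the singularity is a self-contact.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AgPa25} S. Agrawal and N. Patel, \emph{Self-similar solutions to the Hele-Shaw problem with surface tension}, arXiv:2507.19443.

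\bibitem{Bi05} J. Billingham, \emph{The initial surface tension-driven flow of a wedge of viscous fluid}, SIAM J. Appl. Math. \textbf{66} (2005), 510--532.

\bibitem{CaCaGaGoPa26} A. Carballeira, G. Castro-L\'opez, E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, and M. Pasquariello, \emph{Self-similar solutions for capillary water waves}, arXiv:2611.31192.

\bibitem{CrTa98} D. Crowdy and S. Tanveer, \emph{A theory of exact solutions for plane viscous blobs}, J. Nonlinear Sci. \textbf{8} (1998), 261--279.

\bibitem{CuHoKi97} L. J. Cummings, S. D. Howison, and J. R. King, \emph{Conserved quantities in Stokes flow with free surfaces}, Phys. Fluids \textbf{9} (1997), 477--480.

\bibitem{EsPr06} J. Escher and G. Prokert, \emph{Analyticity of solutions to nonlinear parabolic equations on manifolds and an application to Stokes flow}, J. Math. Fluid Mech. \textbf{8} (2006), 1--35.

\bibitem{FrRe02} A. Friedman and F. Reitich, \emph{Quasi-static motion of a capillary drop, I: the two-dimensional case}, J. Differential Equations \textbf{178} (2002), 212--263.

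\bibitem{GaGoNgPa22} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, H. Q. Nguyen, and B. Pausader, \emph{Self-similar solutions for the Muskat equation}, Adv. Math. \textbf{399} (2022), 108294.

\bibitem{GuPr97} M. G\"unther and G. Prokert, \emph{Existence results for the quasistationary motion of a free capillary liquid drop}, Z. Anal. Anwendungen \textbf{16} (1997), 311--348.

\bibitem{Ho90} R. W. Hopper, \emph{Plane Stokes flow driven by capillarity on a free surface}, J. Fluid Mech. \textbf{213} (1990), 349--375.

\bibitem{Kl95} B. Klein Obbink, \emph{Moving boundary problems in relation with equations of L\"owner--Kufareev type}, Ph.D. thesis, Eindhoven University of Technology, 1995.

\bibitem{MiVa99} M. J. Miksis and J.-M. Vanden-Broeck, \emph{Self-similar dynamics of a viscous wedge of fluid}, Phys. Fluids \textbf{11} (1999), 3227--3231.

\bibitem{Po92} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, Berlin, 1992.

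\bibitem{Pr95} G. Prokert, \emph{On the existence of solutions in plane quasistationary Stokes flow driven by surface tension}, European J. Appl. Math. \textbf{6} (1995), 539--558.

\bibitem{Ri92} S. Richardson, \emph{Two-dimensional slow viscous flows with time-dependent free boundaries driven by surface tension}, European J. Appl. Math. \textbf{3} (1992), 193--207.

\bibitem{Ri97} S. Richardson, \emph{Two-dimensional Stokes flows with time-dependent free boundaries driven by surface tension}, European J. Appl. Math. \textbf{8} (1997), 311--329.

\bibitem{TaVa95} S. Tanveer and G. L. Vasconcelos, \emph{Time-evolving bubbles in two-dimensional Stokes flow}, J. Fluid Mech. \textbf{301} (1995), 325--344.

\bibitem{WaYa26} L. Wan and J. Yang, \emph{Self-similar solutions of the three-dimensional Muskat problem with surface tension}, arXiv:2608.00430.

\end{thebibliography}

\end{document}
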